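\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\bX}{\mathbf X}
\newcommand{\vA}{\mathcal A}\newcommand{\vB}{\mathcal B}\newcommand{\vE}{\mathcal E}
\newcommand{\vG}{\mathcal G}\newcommand{\vH}{\mathcal H}\newcommand{\vK}{\mathcal K}
\newcommand{\vO}{\mathcal O}\newcommand{\vT}{\mathcal T}\newcommand{\vU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}\newcommand{\fG}{\mathfrak G}
\newcommand{\e}{\mathrm e}\renewcommand{\i}{\mathrm i}\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Lim}{Lim}
\DeclarePairedDelimiter\inp\langle\rangle
\DeclarePairedDelimiter\norm\lVert\rVert

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
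\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\title[Stationary completeness and the exponent $\sqrt3-1$]{Stationary completeness for long-range $N$-body systems, and optimality of the exponent $\sqrt3-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N$-body Schr\"odinger operators with pair-potentials of decay rate $\mu>\sqrt3-1$, Coulomb potentials included, we prove that every energy in the continuous spectrum which is neither a threshold nor an eigenvalue is stationary complete. The scattering matrix is therefore unitary and strongly continuous at all these energies. This was conjectured by Skibsted, and was known for short-range potentials and for $N=3$. We also prove that the exponent cannot be lowered. We construct a three-body system whose potentials have decay rate $\mu$ for every $\mu<\sqrt3-1$ and which is not asymptotically complete.
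\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Systems of $N$ quantum particles with pair-potentials of size $\vO(|x^a|^{-\mu})$, $\mu>\sqrt3-1$, are asymptotically complete. This is due to Enss \cite{En} for $N=3$ and to Derezi\'nski \cite{De} in general. Being a statement about wave packets, it gives no information at a prescribed energy.

The fixed energy theory for these potentials was set up by Skibsted \cite{Sk1}, extending short-range results of Yafaev \cite{Ya1}. Let $\vE$ be the continuous spectrum of the Hamiltonian $H$ with thresholds and eigenvalues removed. Skibsted constructed the scattering matrix $S(\lambda)$ and the restricted channel wave operators $\Gamma_\beta^\pm(\lambda)$ as weakly continuous functions on $\vE$. He obtained unitarity and strong continuity at those $\lambda$ for which
\begin{equation}\label{eq:Pars}
\sum_{\lambda^\beta<\lambda}\norm{\Gamma^\pm_\beta(\lambda)\psi}^2=\inp{\psi,\delta(H-\lambda)\psi}
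\end{equation}
for all rapidly decaying $\psi$. Such energies are called \emph{stationary complete} (or stationary scattering energies). He showed that almost every $\lambda\in\vE$ is stationary complete, and conjectured that all are. He later proved this for $N=3$ \cite{Sk2} and for short-range potentials \cite{Sk3}. Both papers leave open the long-range case with $N\ge4$, even for Coulomb forces.

Our first result, Theorem \ref{thm:main}, is the full conjecture. The idea is to treat the distance $r=|x_a|$ along a collision plane as time. We compare the Green function with the evolution in $r$ generated by
\[
(\lambda-H^a-I_a(r\omega+x^a))^{1/2},
\]
separately on each ray $\omega$. The part of the Green function which stays near the plane has its internal energy in a countable set. At a sharp internal energy the square root can be linearized with an integrable error. What remains is a time-dependent Schr\"odinger equation to which a theorem of Derezi\'nski applies, and that theorem has no exceptional set of speeds.

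Several tools are borrowed. The conical localization is Yafaev's \cite{Ya2}. The radial estimates use the multiplier method of Ikebe and Sait\=o, see \cite{Sa}. Asymptotic internal energies go back to Sigal and Soffer \cite{SS}, and a Borel calculus at thresholds is used in \cite{Sk2,Sk3}. Since we rely on \cite{De}, we do not obtain a new proof of asymptotic completeness.

Section \ref{sec:prel} lists the results that we quote, and Section \ref{sec:main} states the general theorem. It is proved in Sections \ref{sec:Yaf}--\ref{sec:proof}. Section \ref{sec:ex} proves our second result, Theorem \ref{thm:ex} below, and can be read independently.

\subsection{A principal example, Coulomb systems}
Consider
\[
H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}+\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|},\qquad x_j\in\R^n,\ n\ge3,
\]
with the center of mass removed. The following is a special case of Theorem \ref{thm:main} and Corollary \ref{cor:main}.

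\begin{thm}
For any $N$ and any masses and charges, \eqref{eq:Pars} holds at every $\lambda\in\vE$. The scattering matrix is unitary and strongly continuous on all of $\vE$.
\end{thm}

\subsection{The exponent $\sqrt3-1$}
Yafaev \cite{Ya3} found incomplete three-body systems with $\mu<1/2$. For $\mu>1/2$ three-body completeness is known under extra hypotheses on the potentials \cite{Ge,Wa}. To our knowledge no counterexample was known with $\mu>1/2$. Put $\mu_0=\sqrt3-1$.

\begin{thm}\label{thm:ex}
There are real $V,I\in C^\infty(\R)$ with
\[
V^{(j)}(x)=\vO(|x|^{-\mu_0-j}),\qquad I^{(j)}(x)=\vO(|x|^{-\mu_0-j}\ln^2|x|)\qquad(j\ge0)
\]
as $|x|\to\infty$, such that the following holds for
\begin{equation}\label{eq:3b}
H=-\partial_x^2-\partial_s^2+V(x)+I(s+x)\quad\text{on }L^2(\R^2).
\end{equation}
All channel wave operators $W_\alpha^+$ exist, but their ranges and the eigenvectors of $H$ do not span $L^2(\R^2)$.
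\end{thm}

In suitable coordinates \eqref{eq:3b} describes three particles on a line, with masses $2,1,3$, of which the first and the last do not interact. The standard hypothesis, Condition \ref{cond} below, holds for every $\mu<\mu_0$. Integrating \eqref{eq:Pars} in $\lambda$ gives completeness, so for $\mu<\mu_0$ that formula can fail on a set of positive measure. The two theorems thus decide every decay rate except $\mu=\mu_0$, which we leave open.

\section{Preliminaries}\label{sec:prel}

\subsection{$N$-body Hamiltonians and notation}
We use the setting of \cite{Sk1}. Thus $\bX$ is a Euclidean space, and $\{\bX_a\}_{a\in\vA}$ is a finite family of distinct subspaces. It is closed under intersection and contains $\bX_{a_{\min}}=\bX$ and $\bX_{a_{\max}}=\{0\}$. We write $b\le a$ if $\bX_b\supseteq\bX_a$, and $x=x_a+x^a$ with $x_a\in\bX_a$ and $x^a\in\bX^a=\bX_a^\perp$. Let $p=-\i\nabla$, $\hat x=x/|x|$, $n_a=\dim\bX_a$ and $\vA'=\vA\setminus\{a_{\max}\}$. The sets
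\[
\bX_a'=\bX_a\setminus\textstyle\bigcup_{b\not\le a}\bX_b,\qquad a\in\vA',
\]
partition $\bX\setminus\{0\}$. The unit sphere of $\bX_a$ is $C_a$, and $C_a'=C_a\cap\bX_a'$.

\begin{cond}\label{cond}
For some $\mu\in(0,1)$ and each $a\ne a_{\min}$, the real potential $V_a=V^a_{\rm sr}+V^a_{\rm lr}$ on $\bX^a$ satisfies:
\begin{enumerate}
\item $V^a_{\rm sr}(1-\Delta)^{-1}$ is compact and $|x^a|^{1+\mu}V^a_{\rm sr}(1-\Delta)^{-1}$ is bounded.
\item $V^a_{\rm lr}$ is smooth and $\partial^\gamma V^a_{\rm lr}=\vO(|x^a|^{-\mu-|\gamma|})$ for all $\gamma$.
\end{enumerate}
\end{cond}

Up to Section \ref{sec:proof} we assume this with $\mu>\mu_0$. Let $H^a=(p^a)^2+\sum_{b\le a}V_b$ on $\vH^a=L^2(\bX^a)$, with $H^{a_{\min}}=0$ on $\C$, and let $H=H^{a_{\max}}$ on $\vH=L^2(\bX)$. Put $I_a^{\rm sr}=\sum_{b\not\le a}V^b_{\rm sr}$ and $I_a^{\rm lr}=\sum_{b\not\le a}V^b_{\rm lr}$. The sets $\vT^a=\bigcup_{b\le a}\sigma_{\rm pp}(H^b)$ are closed and countable. The threshold set is $\vT=\bigcup_{a\in\vA'}\vT^a$, and
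\[
\vE=(\min\vT,\infty)\setminus(\vT\cup\sigma_{\rm pp}(H)).
\]

We need some standard facts, see \cite[Chapter 6]{DG}. Let $A^a=\Re(x^a\cdot p^a)$. For $\theta\in C_c^\infty(\R)$ the operator $A^a\theta(H^a)\inp{x^a}^{-1}$ is bounded, and
\begin{equation}\label{eq:lip}
\norm{[\theta(H^a),F(x^a)]}\le C\norm{\nabla F}_\infty .
\end{equation}
If $E\notin\vT^a$, there are $c>0$ and a real $\theta\in C_c^\infty(\R)$ with $\theta(E)=1$ for which the Mourre estimate holds:
\begin{equation}\label{eq:mourre}
\theta(H^a)\,\i[H^a,A^a]\,\theta(H^a)\ge c\,\theta(H^a)^2 .
\end{equation}

Inner products are antilinear in the first entry, and $L^2_\infty=\bigcap_s\inp x^{-s}L^2$. Let $1_j$ be the indicator function of $\{2^j\le\inp x<2^{j+1}\}$. The Besov spaces $\vB$ and $\vB^*$ have norms $\sum_j2^{j/2}\norm{1_jw}$ and $\sup_j2^{-j/2}\norm{1_jw}$. The subspace $\vB_0^*$ is defined by $2^{-j/2}\norm{1_jw}\to0$. We fix a smooth $\chi_+:\R\to[0,1]$ which is $0$ on $(-\infty,4/3]$ and $1$ on $[5/3,\infty)$.

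\subsection{The resolvent and the restricted wave operators}
Let $R(z)=(H-z)^{-1}$ and $\delta(H-\lambda)=\pi^{-1}\Im R(\lambda+\i0)$.

\begin{thm}[\cite{AIIS}, see also \cite{Sk1}]\label{thm:AIIS}
For $\lambda\in\vE$ the limits $R(\lambda\pm\i0):\vB\to\vB^*$ exist and are bounded. There is a real vector field $\mathbf b=\hat x+\vO(|x|^{-1})$, bounded with all its derivatives, such that the self-adjoint operator $B=\mathbf b\cdot p+p\cdot\mathbf b$ satisfies
\[
\chi(B)R(\lambda+\i0)\psi\in\vB_0^*\quad\text{for all }\psi\in\vB,\ \chi\in C_c^\infty((-\infty,0)).
\]
\end{thm}

A channel is a triple $\beta=(b,\lambda^\beta,u^\beta)$ with $b\in\vA'$ and $H^bu^\beta=\lambda^\beta u^\beta$. For each $b$ the $u^\beta$ run through a real orthonormal basis of $\vH_{\rm pp}(H^b)$. For $\lambda^\beta<\lambda$ let $k_\beta=(\lambda-\lambda^\beta)^{1/2}$.

Let $K_b(x_b,k^2)$ be the eikonal phases used in \cite{Sk1} to define the channel wave operators $W^\pm_\beta$. They satisfy $\nabla K_b-k\hat x_b=\vO(|x_b|^{-\mu'})$ for some $\mu'>1/2$. Far out on each ray in $\bX_b'$ they solve $|\nabla K_b|^2+I_b^{\rm lr}=k^2$. Integrating along the ray shows that
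\begin{equation}\label{eq:eik}
K_b(r\omega,k^2)-kr+\frac1{2k}\int_1^rI_b^{\rm lr}(t\omega)\,\d t\quad\text{converges as }r\to\infty,\ \omega\in C_b'.
\end{equation}
For $g\in L^2(C_b)$ put
\begin{align*}
v_\beta^\pm[g]&=u^\beta(x^b)\,\chi_+(|x_b|)\,|x_b|^{(1-n_b)/2}\e^{\pm\i K_b(x_b,k_\beta^2)}g(\pm\hat x_b),\\
c_\beta^\pm&=\e^{\pm\i\pi(n_b-3)/4}(k_\beta/\pi)^{1/2}.
\end{align*}

\begin{thm}[\cite{Sk1}, as stated in {\cite[Subsection 2.2]{Sk2}}]\label{thm:Sk}
For $\lambda\in\vE$, $\lambda^\beta<\lambda$, $\psi\in\vB$ and $g\in L^2(C_b)$ the limits
\[
\inp{g,\Gamma_\beta^\pm(\lambda)\psi}=c_\beta^\pm\lim_{\rho\to\infty}\rho^{-1}\int_{|x|<\rho}\overline{v_\beta^\pm[g]}\;R(\lambda\pm\i0)\psi\,\d x
\]
exist. They define bounded operators $\Gamma^\pm_\beta(\lambda):\vB\to L^2(C_b)$, weakly continuous in $\lambda$. The function $\Gamma^\pm_\beta(\cdot)\psi$ represents $(W_\beta^\pm)^*\psi$ in the spectral representation of $p_b^2+\lambda^\beta$.
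\end{thm}

\subsection{Derezi\'nski's theorem on time-dependent Hamiltonians}

\begin{thm}[\cite{De}, see also {\cite[Chapter 6]{DG}} and \cite{HS}]\label{thm:De}
Let $W(t,x^a)$, $t\ge t_0>0$, be real and smooth with $|\partial_{t,x^a}^\gamma W|\le C_\gamma(t+|x^a|)^{-\mu-|\gamma|}$. Let $U_W(t)$ be the propagator of $H^a+W(t,\cdot)$ from time $t_0$. For each $\varphi\in\vH^a$ there is $\varphi_{\rm pp}\in\vH_{\rm pp}(H^a)$ such that
\[
\lim_{\epsilon\to0}\limsup_{t\to\infty}\norm[\Big]{1_{\{|x^a|\le\epsilon t\}}\Big(U_W(t)\varphi-\e^{-\i tH^a-\i\int_{t_0}^tW(t',0)\d t'}\varphi_{\rm pp}\Big)}=0 .
\]
\end{thm}

This combines two assertions: the asymptotic velocity of $U_W$ exists, and a state of zero asymptotic velocity evolves asymptotically as a bound state. Outside the quoted theorems we only use $\mu>1/2$.

\section{The main result and its consequences}\label{sec:main}

\begin{thm}\label{thm:main}
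Suppose Condition \ref{cond} holds with $\mu>\sqrt3-1$. Then \eqref{eq:Pars} holds for every $\lambda\in\vE$ and every $\psi\in\vB$. Moreover
\begin{equation}\label{eq:exp}
R(\lambda\pm\i0)\psi=\sum_{\lambda^\beta<\lambda}(c_\beta^\pm)^{-1}\,v_\beta^\pm[\Gamma_\beta^\pm(\lambda)\psi],
\end{equation}
with convergence in $\vB^*/\vB_0^*$.
\end{thm}

Let $\vG=\bigoplus_{\lambda^\beta<\lambda}L^2(C_b)$ and $\Gamma^\pm(\lambda)=(\Gamma_\beta^\pm(\lambda))_\beta:\vB\to\vG$. The following assertions are proved in \cite{Sk1} at any energy where \eqref{eq:Pars} holds.

\begin{corollary}\label{cor:main}
At every $\lambda\in\vE$:
\begin{enumerate}[1)]
\item $S(\lambda)$ is unitary on $\vG$, and $S(\lambda)\Gamma^-(\lambda)=\Gamma^+(\lambda)$.
\item $S(\cdot)$ and $\Gamma^\pm(\cdot)$ are strongly continuous.
\item $\Gamma^\pm(\lambda)^*$ are isomorphisms of $\vG$ onto $\{\phi\in\vB^*\mid(H-\lambda)\phi=0\}$.
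\end{enumerate}
\end{corollary}

Norm continuity of $S(\cdot)$ can fail even for short-range potentials \cite[Subsection 7.6]{Ya1}.

By complex conjugation it suffices to prove Theorem \ref{thm:main} for the upper sign. We fix $\lambda\in\vE$ and $\psi\in L^2_\infty$, and write
\[
u=R(\lambda+\i0)\psi,\qquad\nu=(1+\mu)/2,\qquad\norm w_{2,-\nu}^2=\sum_{|\gamma|\le2}\norm{\inp x^{-\nu}\partial^\gamma w}^2 .
\]
By local elliptic estimates $\partial^\gamma u\in\vB^*$ for $|\gamma|\le2$, so $\norm u_{2,-\nu}<\infty$.

Most of the proof takes place near one direction $e\in C_a'$, $a\in\vA'$. Choose an open cone $\vU\ni e$ on which $|x^a|\le|x_a|$ and $|x^b|\ge c|x|$ for all $b\not\le a$. Using a conical cutoff, choose a real $W\in C^\infty(\bX)$ with
\[
\partial^\gamma W=\vO(\inp x^{-\mu-|\gamma|}),\qquad W=I_a^{\rm lr}\text{ on }\vU,
\]
and put $\widetilde H=H^a+p_a^2+W$. On $\vU$ we have $(\widetilde H-\lambda)u=\psi-I_a^{\rm sr}u$, whence
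\begin{equation}\label{eq:loc}
\inp x^{\nu}1_\vU(\widetilde H-\lambda)u\in L^2 .
\end{equation}

\section{Yafaev type constructions}\label{sec:Yaf}

The constructions of this section are those of \cite{Ya2}. We include proofs since we need a local form. Call a real $m\in C^\infty(\bX\setminus\{0\})$ \emph{admissible} if it is positively homogeneous of degree one and, for each $b\in\vA'$, satisfies $m(x)=m(x_b)$ in a conical neighbourhood of $\bX_b\setminus\{0\}$. Let $P_b(x)$ be the orthogonal projection onto $\bX_b\ominus\R x_b$, so that $\nabla^2|x_b|=P_b(x)/|x_b|$.

\begin{lemma}\label{lem:adm}
\begin{enumerate}[1)]
\item For $e\in C_a'$ and $\delta>0$ there is a convex admissible $m_*$ with $|x|\le m_*\le(1+\delta)|x|$ which is a multiple of $|x_a|$ near $e$.
\item For $e$ and $\vU$ as above there is an admissible $m$, supported in $\vU$, with $m=|x_a|$ near $e$.
\item For each admissible $m$ there is a convex admissible $m_*$ with $\pm\nabla^2m\le\nabla^2m_*$.
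\end{enumerate}
\end{lemma}

\begin{proof}
1) For small $\epsilon>0$ let $t_b$, $b\in\vA'$, be independent random variables with smooth densities supported in $[1+2\epsilon^{n_b},1+3\epsilon^{n_b}]$. Let $m_*(x)$ be the expectation of $\max_bt_b|x_b|$. It is convex and homogeneous, and $|x|\le m_*\le(1+3\epsilon)|x|$. Smoothness follows from
\[
m_*(x)=\int_0^\infty\Big(1-\prod_b\mathbb P(t_b|x_b|\le t)\Big)\d t,
\]
where the product vanishes for $t\le|x|$.

Let $|x|=1$ and $|x^b|^2\le\epsilon^{\dim\bX}$, and let the maximum be attained at $c$. Then $t_c|x_c|\ge1$, so $|x^c|^2\le6\epsilon^{n_c}$. Suppose $\bX_c\not\subseteq\bX_b$, and put $\bX_d=\bX_b\cap\bX_c$. Then $n_d<n_c$ and $|x^d|^2\le C\epsilon^{n_c}$. Hence $d\in\vA'$ and
\[
t_d|x_d|\ge(1+2\epsilon^{n_c-1})(1-C\epsilon^{n_c})>t_c,
\]
a contradiction. So only $c\ge b$ contribute near $\bX_b$, and $m_*$ is admissible. Finally $|e_c|<1$ for $c>a$, so for small $\epsilon$ only $c=a$ contributes near $e$.

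2) Take $m_*$ from 1) with $\delta$ small. Let $m$ be a suitable multiple of $m_*\,g(e\cdot x/m_*)$, where $g$ is smooth, $g=0$ below $1-3\delta$ and $g=1$ above $1-2\delta$. Its support lies in $\vU$, which meets $\bX_b$ only if $b\le a$. For such $b$ we have $e\cdot x=e\cdot x_b$, so $m$ is admissible.

3) Near a point of $C_b'$, homogeneity gives $\nabla^2m=P_b(\nabla^2m)P_b$. So a multiple of a function from 1) works near that point. Cover the unit sphere by finitely many such neighbourhoods and add the functions.
\end{proof}

For admissible $m$ put $\tilde m=\chi_+(|x|)m$ and $M=\nabla\tilde m\cdot p+p\cdot\nabla\tilde m$. Let $H'$ denote $H-\lambda$ or $\widetilde H-\lambda$. If $w_1,w_2\in H^2_{\rm loc}$ and $\supp w_1\cap\supp\tilde m$ is bounded, then
\begin{equation}\label{eq:comm}
\begin{split}
\i\inp{H'w_1,Mw_2}-\i\inp{Mw_1,H'w_2}={}&4\int_{|x|>2}\inp{\nabla w_1,\nabla^2m\,\nabla w_2}\,\d x\\
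&+\vO(\norm{w_1}_{2,-\nu}\norm{w_2}_{2,-\nu}).
\end{split}
\end{equation}
Indeed, $\i[p^2,M]=4p\cdot\nabla^2\tilde m\,p-\Delta^2\tilde m$ and $\nabla W=\vO(\inp x^{-2\nu})$. Only the $\bX^b$-component of $\nabla\tilde m$ enters $[V_b,M]$, and on its support $\inp{x^b}\ge c\inp x$. There $\nabla V^b_{\rm lr}=\vO(\inp x^{-2\nu})$. The two terms containing $V^b_{\rm sr}$ are estimated separately by Condition \ref{cond}.

For convex admissible $m_*$ put $\norm w_{m_*}^2=\int_{|x|>2}\inp{\nabla w,\nabla^2m_*\nabla w}\,\d x$.

\begin{lemma}\label{lem:Q}
Let $w\in\vB^*\cap H^2_{\rm loc}$ and $F=H'w\in L^2$. Then $\partial^\gamma w\in\vB^*$ for $|\gamma|\le2$, and
\[
\norm w_{2,-\nu}^2+\norm w_{m_*}^2\le C\Big(\norm w_{\vB^*}^2+\norm F^2+\int|F|\,(|w|+|\nabla w|)\,\d x\Big).
\]
In particular $\norm u_{m_*}<\infty$.
\end{lemma}

\begin{proof}
Local elliptic estimates give $\norm{\partial^\gamma w}_{\vB^*}\le C(\norm w_{\vB^*}+\norm F)$, which controls $\norm w_{2,-\nu}$. Apply \eqref{eq:comm} to $m_*$ and $w_1=w_2=(1-\chi_+(|x|/\rho))w$. On the left side, the terms where $H'$ differentiates the cutoff are at most $C\rho^{-1}\norm w^2_{H^1(|x|<2\rho)}$. Since $\nabla^2m_*\ge0$, we can let $\rho\to\infty$.
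\end{proof}

\section{Spectral analysis at infinity}\label{sec:inf}

Fix a free ultrafilter on $\N$, and let $\Lim$ denote the corresponding limit in $\rho\in\N$. Let $\widetilde\vK$ be the Hilbert space of bounded sequences $z=(z_\rho)$ in $\vH$, with $\inp{z,z'}=\Lim\inp{z_\rho,z'_\rho}$, modulo null vectors. Any bounded sequence of operators acts on it. Let $\vK$ be the closed subspace spanned by the sequences which are bounded in $H^1$ and supported in $\{|x|\le C\rho\}$ for some $C$.

For $\varphi$ continuous and vanishing at infinity, the operators $\varphi(x/\rho)$, $\varphi(p)$ and $\varphi(H^a)$ give non-degenerate $*$-representations on $\vK$. They are therefore functions of self-adjoint operators on $\vK$, which we denote by $y$, $p$ and $H^a$. By \eqref{eq:lip} and its analogue for $p$, the operator $y$ commutes with $p$ and with $H^a$. Also $p_a$ commutes with $H^a$. The purpose of $\vK$ is that Borel functions such as $1_{\bX_a}(y)$ and $1_{\{\tau\}}(H^a)$ are now available.

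For $w\in\vB^*$ and $f\in C_c^\infty(\bX\setminus\{0\})$ put
\[
w_f=(\rho^{-1/2}f(x/\rho)w)_\rho .
\]
This vanishes for $w\in\vB_0^*$. If $\partial^\gamma w\in\vB^*$ for $|\gamma|\le2$, then $w_f\in\vK$ and $(pw)_f=p\,w_f$.

\begin{lemma}\label{lem:out}
The joint spectral measure of $(y,p)$ in the state $u_f$ is concentrated on the set of $(y,\xi)$ such that $\xi_b\in[0,\infty)\,y$, where $b$ is determined by $y\in\bX_b'$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:adm} and \ref{lem:Q}, $|x|^{-1/2}P_b\nabla u$ is square integrable at infinity in a cone around any point of $C_b'$. Hence $P_b(y)\xi=0$ almost everywhere over $\bX_b'$, that is, $\xi_b\in\R y$. It remains to show that $y\cdot\xi\ge0$.

Let $\chi\in C_c^\infty((-\infty,0))$. Since $[B,F]=-2\i\,\mathbf b\cdot\nabla F$, we have $\norm{[\chi(B),F]}\le C\norm{\nabla F}_\infty$. So $[\chi(B),f(x/\rho)]$ has norm $\vO(\rho^{-1})$. On functions supported in $|x|\sim2^j\rho$ it has norm $\vO(2^{-j}\rho^{-1})$, as one sees by commuting with a function that separates the supports. Summing over $j$ gives $\chi(B)u_f=(\chi(B)u)_f$, which is zero by Theorem \ref{thm:AIIS}.

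A vector whose $(y,p)$-spectrum is compact in $(\bX\setminus\{0\})\times\bX$ has a representative which is bounded in $H^2$ and supported in $|x|\sim\rho$. On it $B$ acts as $2\hat y\cdot p$. Hence the resolvents of $B$ and $2\hat y\cdot p$ agree on $1_{\{y\ne0\}}\vK$. We conclude that $\chi(2\hat y\cdot p)u_f=0$.
\end{proof}

\begin{lemma}\label{lem:pp}
For $a\in\vA'$ put $z_{a,\tau}=1_{\{\tau\}}(H^a)1_{\bX_a'}(y)u_f$. Then
\[
1_{\bX_a'}(y)u_f=\sum_{\tau\in\vT^a,\ \tau<\lambda}z_{a,\tau}\qquad\text{and}\qquad\hat y\cdot p\,z_{a,\tau}=(\lambda-\tau)^{1/2}z_{a,\tau}.
\]
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $\supp f\subset\vU$, with $\vU$ as in Section \ref{sec:main}. Let $\theta$ be as in \eqref{eq:mourre} and put $\tilde A=\theta(H^a)A^a\theta(H^a)$. Let $j\in C_c^\infty(\{|y^a|<1\})$ equal $1$ near $0$, and put
\[
f_\epsilon(y)=f(y)j(y^a/\epsilon),\qquad w_\rho=\rho^{-1/2}f_\epsilon(x/\rho)u .
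\]
Then $\norm{A^a\theta(H^a)w_\rho}\le C(1+\epsilon\rho)$. Take $f_1\in C_c^\infty(\bX\setminus\{0\})$ equal to $1$ on $\supp f$. By \eqref{eq:loc},
\[
\Lim\rho\norm{(\widetilde H-\lambda)w_\rho}=2\norm{\nabla f_\epsilon(y)\cdot p\,u_{f_1}}\le C+C\epsilon^{-1}\norm{1_{\{0<|y^a|\le\epsilon\}}|p|u_{f_1}} .
\]
The last norm tends to zero with $\epsilon$. Multiplying the two bounds gives
\[
\lim_{\epsilon\to0}\Lim\inp{w_\rho,\i[\widetilde H,\tilde A]w_\rho}=0 .
\]

The operator $p_a^2$ commutes with $\tilde A$. Where $|x_a|\sim\rho$ we have $[W,\theta(H^a)]=\vO(\rho^{-1-\mu})$ and $[W,A^a]=\vO(\rho^{-\mu})$, so $W$ contributes $\vO(\rho^{-\mu})$. Hence \eqref{eq:mourre} yields $\theta(H^a)1_{\bX_a}(y)u_f=0$. The spectral measure of $H^a$ in $1_{\bX_a'}(y)u_f$ is thus carried by the countable set $\vT^a$.

By \eqref{eq:loc} also $(H^a+p_a^2-\lambda)u_f=0$, so $p_a^2=\lambda-\tau$ on $z_{a,\tau}$. As $\lambda\notin\vT^a$, only $\tau<\lambda$ occur. The last assertion now follows from Lemma \ref{lem:out}.
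\end{proof}

\section{A radial model}\label{sec:rad}

Fix $a$, $e$, $\vU$ and $W$ as in Section \ref{sec:main}. Fix $\tau\in\vT^a$ with $\tau<\lambda$, and put $k_\tau=(\lambda-\tau)^{1/2}$. Choose a smooth non-decreasing function $h$, constant near $\pm\infty$, with $\sup h<\lambda$ and $h(E)=E$ on an open interval $\Lambda\ni\tau$. Choose a real $\theta\in C_c^\infty(\Lambda)$ equal to $1$ near $\tau$. We write $h$ and $\theta$ also for $h(H^a)$ and $\theta(H^a)$. Both satisfy \eqref{eq:lip}.

Write $x_a=r\omega$ and $\fG=L^2(C_a;\vH^a)$. Let $W(r)$ be multiplication by $W(r\omega+x^a)$ on $\fG$. A prime denotes $\partial_r$. For large $r_0$ consider
\[
L=-\partial_r^2-r^{-2}\Delta_\omega+h+W(r)\quad\text{on }L^2((r_0,\infty);\fG),
\]
with the Dirichlet condition at $r_0$. If $n_a=1$, all angular derivatives are zero. Let $\fB$, $\fB^*$ and $\fB_0^*$ be the Besov spaces of $\fG$-valued functions of $r>r_0$. Put
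\[
k(r)=(\lambda-h-W(r))^{1/2}\ge c>0 .
\]
By the Cauchy integral formula,
\begin{equation}\label{eq:k}
\norm{k'}+r^{-1}\norm{\nabla_\omega k}\le Cr^{-1-\mu}.
\end{equation}
Define unitary operators $U(r)$ on $\fG$ by $U'=\i kU$ and $U(r_0)=1$. They act separately for each $\omega$.

\subsection{Radiation estimates}
Fix $\sigma\in(1/2,\mu)$.

\begin{lemma}\label{lem:G}
For large $r_0$ there are bounded operators $G_\pm:\fB\to\fB^*$ with $\inp{G_-F_1,F_2}=\inp{F_1,G_+F_2}$ and the following properties. The function $v=G_\pm F$ solves $(L-\lambda)v=F$, and with $q=r^{-1}\nabla_\omega v$,
\begin{equation}\label{eq:G1}
\norm v_{\fB^*}+\norm{v'}_{\fB^*}+\norm q_{\fB^*}\le C\norm F_\fB .
\end{equation}
If $F$ has bounded support, then
\begin{equation}\label{eq:G2}
\int_{r_0}^\infty r^{2\sigma-1}\big(\norm{v'\mp\i kv}^2+\norm q^2\big)\,\d r<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ have bounded support, $0<\epsilon\le1$ and $v=(L-\lambda-\i\epsilon)^{-1}F$. This function and its derivatives lie in all polynomially weighted $L^2$-spaces. The operator $\kappa=(\lambda+\i\epsilon-h-W)^{1/2}$ satisfies \eqref{eq:k}, $\Re\kappa\ge c$ and $\Im\kappa\ge0$. For $D=v'-\i\kappa v$ the equation gives
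\begin{align*}
D'&=-\i\kappa D-r^{-2}\Delta_\omega v-F-\i\kappa'v,\\
q'&=\i\kappa q-r^{-1}q+r^{-1}\nabla_\omega D+\i r^{-1}(\nabla_\omega\kappa)v .
\end{align*}
In the derivative of $\mathcal N=\norm D^2-\norm q^2$ the terms $\inp{D,\Delta_\omega v}$ cancel. Thus
\[
\mathcal N'\ge2r^{-1}\norm q^2-2\norm D\norm F-Cr^{-1-\mu}(\norm D+\norm q)\norm v .
\]
Also $\mathcal N(r_0)\ge0$. Let $\Xi>0$ be a weight with $0\le r\Xi'\le2\sigma\Xi$. Integrating $(\Xi\mathcal N)'$ and using $\sigma<1$, we get
\begin{equation}\label{eq:mult}
\int\Xi'(\norm D^2+\norm q^2)\,\d r\le C\int\Xi\,(\norm D+\norm q)(\norm F+r^{-1-\mu}\norm v)\,\d r .
\end{equation}
The weights $\Xi=r/(r+\rho)$, $\rho\ge1$, give
\[
\norm D_{\fB^*}+\norm q_{\fB^*}\le C(\norm F_\fB+r_0^{-\mu}\norm v_{\fB^*}).
\]
Next, $(\Im\inp{v,v'})'\le\norm v\norm F$, and therefore
\begin{equation}\label{eq:flux}
c\norm v^2\le\Im\inp{v,v'}-\Im\inp{v,D}\le C\norm v_{\fB^*}\norm F_\fB+\norm v\norm D .
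\end{equation}
Hence $\norm v_{\fB^*}\le C(\norm F_\fB+\norm D_{\fB^*})$. The constants do not depend on $\epsilon$ or on large $r_0$, so \eqref{eq:G1} follows for large $r_0$. With $\Xi=r^{2\sigma}$ and $\sigma<\mu$, \eqref{eq:mult} then bounds $\int r^{2\sigma-1}(\norm D^2+\norm q^2)\,\d r$ uniformly in $\epsilon$.

Complex conjugation gives the same bounds for $\lambda-\i\epsilon$. Define $G_\pm$ as the weak$^*$ limits of $(L-\lambda\mp\i/\rho)^{-1}$ along the ultrafilter. All the assertions pass to the limit.
\end{proof}

\begin{lemma}\label{lem:U}
If $F\in\fB$ has bounded support, then $G_+F-U(\cdot)\varphi\in\fB_0^*$ for some $\varphi\in\fG$.
\end{lemma}

\begin{proof}
Let $v=G_+F$, $D=v'-\i kv$ and $Y=v'+\i kv$. Then
\[
Y'=\i kY-r^{-2}\Delta_\omega v+(\i k'v-F),
\]
and the last term is integrable in $r$. Let $g\in H^1(C_a;\vH^a)$ and $w(r)=U(r)U(T)^*g$ for $r\ge T$. By \eqref{eq:k}, $\norm{\nabla_\omega w}\le\norm{\nabla_\omega g}+Cr^{1-\mu}\norm g$. We integrate $\inp{w,Y}'$, moving one angular derivative onto $w$. By \eqref{eq:G2} and $\mu+\sigma>1$,
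\begin{equation}\label{eq:test}
\sup_{r\ge T}|\inp{w(r),Y(r)}-\inp{g,Y(T)}|\le CT^{-\sigma}\norm{\nabla_\omega g}+o(1)\norm g\quad(T\to\infty).
\end{equation}

Call $r$ regular if $\norm{D(r)}+\norm{q(r)}\le r^{-\sigma}$. By \eqref{eq:G2} the other points have finite measure with respect to $\d r/r$. Since $\Im\inp{v,v'}$ is eventually constant, the first inequality of \eqref{eq:flux} gives $\norm v\le C(1+\norm D)$. So $U^*Y$ has a weak limit $\varphi_1$ along some sequence of regular points tending to infinity. By \eqref{eq:test},
\[
|\inp{g,U(T)\varphi_1-Y(T)}|\le CT^{-\sigma}\norm{\nabla_\omega g}+o(1)\norm g .
\]

Let $T\to\infty$ through regular points. The choice $g=U(T)g_0$, with $g_0\in H^1$ fixed, shows that $U(T)^*Y(T)\to\varphi_1$ weakly. Next choose $g=2\i k(T)v(T)=Y(T)-D(T)$. Then $\norm{\nabla_\omega g}\le CT^{1-\sigma}$, and $\sigma>1/2$ gives $\inp{Y(T),U(T)\varphi_1-Y(T)}\to0$. So the convergence is strong.

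The derivative $U^*(k^{-1})'U$ of $U^*k^{-1}U$ is integrable, so $U^*k^{-1}U$ converges in norm. Hence $U^*v=U^*(2\i k)^{-1}(Y-D)$ has a limit $\varphi$ through regular points. The other points contribute $o(\rho)$ to $\int_\rho^{2\rho}\norm{v-U\varphi}^2\d r$, because $\norm v\le C(1+\norm D)$.
\end{proof}

\subsection{Linearization at a sharp internal energy}
The operator $Z(r)=h-\tau+W(r)$ commutes with $k(r)$, so $(U^*ZU)'=U^*W'U$ is integrable. Hence $h^+=\lim_{r\to\infty}U^*hU$ exists in norm.

\begin{lemma}\label{lem:ray}
Let $\varphi\in\fG$ with $h^+\varphi=\tau\varphi$, and put
\[
\Theta(r,\omega)=k_\tau r-\frac1{2k_\tau}\int_{r_0}^rW(t\omega)\,\d t .
\]
There is $\varphi_{\rm pp}\in L^2(C_a;\ker(H^a-\tau))$ such that
\[
\lim_{\epsilon\to0}\limsup_{r\to\infty}\norm[\big]{1_{\{|x^a|\le\epsilon r\}}\big(U(r)\varphi-\e^{\i\Theta(r,\cdot)}\varphi_{\rm pp}\big)}_\fG=0 .
\]
\end{lemma}

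\begin{proof}
Fix $\omega$ outside a null set, and let $\zeta(r)=(U(r)\varphi)(\omega)\in\vH^a$. Then $Z\zeta\to0$ and $Z^2\zeta\to0$. We have
\[
(U^*Z\zeta)'=U^*Z'\zeta,\qquad(U^*Z^2\zeta)'=U^*(2Z'Z+[Z,Z'])\zeta .
\]
Here $Z'=\vO(r^{-1-\mu})$, and $[Z,Z']=[h,W']=\vO(r^{-2-\mu})$ by \eqref{eq:lip}. Integrating from infinity gives first $Z\zeta=\vO(r^{-\mu})$ and then $Z^2\zeta=\vO(r^{-2\mu})$. Since $k=(k_\tau^2-Z)^{1/2}$, the spectral theorem yields
\[
k\zeta=\big(k_\tau-Z/(2k_\tau)\big)\zeta+\vO(r^{-2\mu}).
\]

Put $r=2k_\tau t$ and $\tilde\zeta(t)=\e^{-\i k_\tau r-\i\tau t}\theta\zeta(r)$. Using $\theta h=H^a\theta$ and $[\theta,W]=\vO(r^{-1-\mu})$, we get
\[
\i\partial_t\tilde\zeta=\big(H^a+W(2k_\tau t\omega+x^a)\big)\tilde\zeta+\vO(t^{-2\mu}).
\]
The error is integrable, so $\tilde\zeta$ is asymptotic to an exact solution. Theorem \ref{thm:De} provides a vector $\varphi_{\rm pp}(\omega)$. Since $(H^a-\tau)\tilde\zeta\to0$, this vector is orthogonal to all eigenvectors with eigenvalue different from $\tau$. As $(1-\theta)\zeta\to0$, the assertion holds for this $\omega$.

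Finally $\varphi_{\rm pp}(\omega)$ is the weak limit of $\e^{-\i\Theta}\zeta$. So it is measurable in $\omega$ and has norm at most $\norm{\varphi(\omega)}$. We integrate over $\omega$, using the reverse Fatou lemma and dominated convergence.
\end{proof}

\section{Proof of stationary completeness}\label{sec:proof}

Keep the notation of Section \ref{sec:rad}. Take $m$ and then $m_*$ from Lemma \ref{lem:adm} 2) and 3). Fix a real $\eta\in C_c^\infty((0,\infty))$, positive on $[1,2]$, with $\int\eta^2=1$. Let $f(y)=\eta(|y_a|)f_1(y^a)$, where $f_1\in C_c^\infty(\bX^a)$ is chosen so that $f=\eta(|y_a|)$ on $\vU$. For a $\fG$-valued function $w$ of $r$, define a function on $\bX$ by
\[
Jw=\chi_+(r/r_0)\,r^{(1-n_a)/2}\,\theta w .
\]
Since $|x|\le2r$ on $\vU$, we have $J^*Mu\in\fB^*$.

\subsection{Comparison with the radial model}

\begin{lemma}\label{lem:cmp}
There are $F_j\in\fB$ of bounded support such that $G_+F_j\to J^*Mu$ in $\fB^*$.
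\end{lemma}

\begin{proof}
{\bf I.} Let $F\in\fB$ have bounded support and put $w=G_-F$. Then
\[
(\widetilde H-\lambda)Jw=JF+Ew,\qquad\norm{r^{(n_a-1)/2}Ew}_\fG\le Cr^{-1-\mu}(\norm w+\norm{w'}).
\]
The term $Ew$ collects the derivatives of the cutoff, the commutator $[W,\theta]$ and a multiple of $r^{-2}Jw$. Let $\mathcal Y$ be the Hilbert space with norm
\[
\norm w_{\mathcal Y}^2=\norm{Jw}_{2,-\nu}^2+\norm{Jw}_{m_*}^2+\int_{r_0}^\infty r^{-2\nu}(\norm w^2+\norm{w'}^2)\,\d r .
\]
As $p^a\theta$ is bounded, \eqref{eq:G1} and Lemma \ref{lem:Q} give
\begin{equation}\label{eq:Y}
\norm{G_-F}_{\mathcal Y}\le C\norm F_\fB .
\end{equation}

{\bf II.} We claim that
\begin{equation}\label{eq:dual}
|\inp{F,J^*Mu}|\le C\norm{G_-F}_{\mathcal Y}.
\end{equation}
Let $\chi_\rho=\int_{r/\rho}^\infty\eta^2$. Apply \eqref{eq:comm} to $w_1=\chi_\rho Jw$ and $w_2=u$. By \eqref{eq:loc}, $\pm\nabla^2m\le\nabla^2m_*$ and $\norm u_{m_*}<\infty$,
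\[
\limsup_{\rho\to\infty}|\inp{(\widetilde H-\lambda)\chi_\rho Jw,Mu}|\le C\norm w_{\mathcal Y}.
\]
Here we used that $\nabla\chi_\rho$ contributes $\vO(\rho^{-1})$ to $\norm{\chi_\rho Jw}_{m_*}$. Along the ultrafilter the inner product tends to
\[
\inp{F,J^*Mu}+\inp{Ew,Mu}+2\inp{(\partial_rJw)_f,(Mu)_f}.
\]
The second term is $\vO(\norm w_{\mathcal Y})$. We show that the third vanishes.

Let $P=\hat y_a\cdot p_a$. By \eqref{eq:G2} we have $P(Jw)_f=-(\lambda-h)^{1/2}(Jw)_f$. The operator $(\lambda-h)^{1/2}$ is strictly positive and commutes with $P$. So $(\partial_rJw)_f=\i P(Jw)_f$ lies in the spectral subspace $\{P<0\}$.

On the other hand $(Mu)_f=2\nabla m(y)\cdot p\,u_f$. A point $y\in\vU$ lies in $\bX_b'$ for some $b\le a$, and then $\xi_b\in[0,\infty)y$ implies $\xi_a\in[0,\infty)y_a$. By Lemma \ref{lem:out}, $(Mu)_f$ lies in $\{P\ge0\}$. This proves \eqref{eq:dual}.

{\bf III.} By \eqref{eq:dual} there is a bounded antilinear functional $l$ on $\mathcal Y$ with $\inp{F,J^*Mu}=l(G_-F)$. The functionals $\inp{\cdot,F'}$, with $F'\in\fB$ of bounded support, separate the points of the Hilbert space $\mathcal Y$. They are therefore dense in its antidual. Choose $F_j$ with $\inp{\cdot,F_j}\to l$. By \eqref{eq:Y},
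\[
|\inp{F,J^*Mu-G_+F_j}|=|l(G_-F)-\inp{G_-F,F_j}|\le o(1)\norm F_\fB .\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}
We write $w_\eta$ for the vector defined with the cutoff $\eta(|y|)$, and put $e_\beta[g]=(v_\beta^+[g])_\eta$. Each $e_\beta:L^2(C_b)\to\vK$ is an isometry with range in that of $1_{\bX_b'}(y)$. Since the $u^\beta$ belonging to one $b$ are orthonormal, the ranges are mutually orthogonal. Let $z_{a,\tau}$ be the components of $u_\eta$ given by Lemma \ref{lem:pp}.

\medskip\noindent{\bf I.} \emph{The vector $z_{a,\tau}$ lies in the closed span of the $e_\beta[g]$ with $\beta=(a,\tau,u^\beta)$.}

For $v\in\fB^*$ put $[v]=(\rho^{-1/2}\eta(r/\rho)r^{(1-n_a)/2}v)_\rho\in\widetilde\vK$. This map is bounded and vanishes on $\fB_0^*$, and $\norm{[U\varphi]}=\norm\varphi$. In particular the vectors $[U\varphi]$ form a closed subspace. By Lemmas \ref{lem:U} and \ref{lem:cmp} there is $\varphi\in\fG$ with
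\[
\theta(H^a)(Mu)_f=[J^*Mu]=[U\varphi].
\]

For $\theta_1\in C_c^\infty(\Lambda)$ we have $\theta_1(H^a)=\theta_1(h)$, and so $\theta_1(H^a)[U\varphi]=[U\theta_1(h^+)\varphi]$. Letting $\theta_1$ decrease to $1_{\{\tau\}}$ gives
\[
1_{\{\tau\}}(H^a)(Mu)_f=[U1_{\{\tau\}}(h^+)\varphi].
\]
Multiply by $j(x^a/\epsilon\rho)$, with $j$ as in the proof of Lemma \ref{lem:pp}, and let $\epsilon\to0$. By Lemma \ref{lem:ray},
\[
1_{\bX_a}(y)1_{\{\tau\}}(H^a)(Mu)_f=[\e^{\i\Theta}\varphi_{\rm pp}].
\]

Let $\zeta\in C_c(C_a')$ be supported close to $e$. For $y\in\bX_a$ with $\hat y\in\supp\zeta$ we have $\nabla m(y)=\hat y$, $f(y)=\eta(|y|)$ and $W(y)=I_a^{\rm lr}(y)$. By Lemma \ref{lem:pp},
\[
2k_\tau\,\zeta(\hat y)z_{a,\tau}=[\e^{\i\Theta}\zeta\varphi_{\rm pp}].
\]
By \eqref{eq:eik} we may replace $\Theta$ by $K_a$ at the cost of a phase depending only on $\omega$. Expanding $\varphi_{\rm pp}$ in the $u^\beta$, we see that $\zeta(\hat y)z_{a,\tau}$ lies in the stated span. Since $e\in C_a'$ was arbitrary, a partition of unity gives this for all $\zeta\in C_c(C_a')$. Now let $\zeta\uparrow1$.

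\medskip\noindent{\bf II.} It follows that $u_\eta=\sum_\beta e_\beta[g_\beta]$ for some $g_\beta$. By partial integration the sharp cutoff in Theorem \ref{thm:Sk} may be replaced by $\eta(|x|/\rho)^2$. Hence $\Gamma_\beta^+(\lambda)\psi=c_\beta^+g_\beta$.

Compute $\inp{u,\i[H,\chi]u}$ for $\chi=\int_{|x|/\rho}^\infty\eta^2$, and take the limit. With Lemma \ref{lem:pp} we obtain
\[
\Im\inp{\psi,u}=\inp{u_\eta,\hat y\cdot p\,u_\eta}=\sum_\beta k_\beta\norm{g_\beta}^2=\pi\sum_\beta\norm{\Gamma_\beta^+(\lambda)\psi}^2 .
\]
This is \eqref{eq:Pars}. For a finite set $\mathcal S$ of channels,
\[
\norm[\Big]{\Big(u-\sum_{\beta\in\mathcal S}v_\beta^+[g_\beta]\Big)_\eta}^2=\sum_{\beta\notin\mathcal S}\norm{g_\beta}^2 .
\]
The right side does not depend on the ultrafilter, so the left side is an ordinary limit as $\rho\to\infty$. Up to a constant it dominates the squared norm in $\vB^*/\vB_0^*$, which proves \eqref{eq:exp}. Since $\inf_\beta k_\beta>0$, both formulas extend to $\psi\in\vB$ by continuity. \qed

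\section{Failure of completeness below $\sqrt3-1$}\label{sec:ex}

We prove Theorem \ref{thm:ex}. The notation of this section is independent of the previous ones. Put
\begin{equation}\label{eq:ell}
\ell=1/\mu_0=1+\mu_0/2\in(1,2).
\end{equation}

The pair with relative coordinate $x$ starts in a bound state of energy zero. We add a well of width $R$ and depth about $R^{-\mu_0}$, which has a level near zero and level spacing about $R^{-1-\mu_0/2}$. At times $T\gg R^{1+\mu_0/2}$ the old and the new state form a two-level system. The third particle can steer this system if it exerts a force of size $1/(RT)$. By \eqref{eq:ell} this is about $T^{-1-\mu_0}$. We use the force to move the pair into the new well, and then repeat with a much larger $R$. The pair separates, but with zero velocity.

\subsection{A two-level system}
For $\epsilon\in(0,1)$ and $\Lambda>0$ put
\[
\mathsf M=\begin{pmatrix}\Lambda&b\\b&d\end{pmatrix}=\Lambda\begin{pmatrix}1&\epsilon\\\epsilon&\epsilon^2\end{pmatrix},\qquad\mathsf P=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad n=\frac{(-\epsilon,1)}{\sqrt{1+\epsilon^2}}\in\ker\mathsf M .
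\]

\begin{lemma}\label{lem:two}
For each $\epsilon$ there are $\Lambda$ and a real $f\in C_c^\infty((1/2,4))$ with $\int f=0$ such that, for all $v\in[1,2]$, the solution of
\[
\i\partial_\sigma c=(\mathsf M+f(v\sigma)\mathsf P)c,\qquad c(0)=(1,0),
\]
satisfies $\operatorname{dist}(c(10),\C n)\le C\epsilon$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
First take $f(\sigma)=2\Lambda(2-\sigma)$ on $[1,2]$, $f=-\Lambda$ on $(2,3]$ and $f=0$ elsewhere. The vector $(1,0)$ is within $C\epsilon$ of an eigenvector of $\mathsf M$, and also of the lower eigenvector of $\mathsf M+2\Lambda\mathsf P$. For $1\le v\sigma\le2$ the matrix is $\Lambda$ times a smooth family with gap at least $2\epsilon$. For large $\Lambda$ the adiabatic theorem \cite{Ka} shows that $c(2/v)$ is within $C\epsilon$ of $\C n$, the lower eigenspace of $\mathsf M$. This persists, since $n$ is within $C\epsilon$ of an eigenvector of $\mathsf M-\Lambda\mathsf P$.

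Finally mollify $f$. This changes $c$ by at most the $L^1$-norm of the change in $f$.
\end{proof}

\subsection{Adding a wide well}
Call a pair $(V,\varphi)$ of real smooth functions on $\R$ \emph{prepared} if $\norm\varphi=1$, $-\varphi''+V\varphi=0$, and $\varphi$ is a nonzero multiple of $\exp(-|x|^{1/2})$ on $(-\infty,-1]$ and of $x^{-\ell}$ on some half-line $[x_0,\infty)$. Then $V=\ell(\ell+1)x^{-2}$ for $x\ge x_0$. We may take $x_0$ as large as we like.

\begin{lemma}\label{lem:well}
Let $(V,\varphi)$ be prepared and let $\mathsf M$ be given. Along a sequence $R\to\infty$ there are prepared pairs $(\widetilde V,\tilde\varphi)$, unit vectors $\psi$, and numbers $m\in[1/5,1]$ and $T\asymp R^\ell(\ln R)^{\ell+1}$ with the following properties.
\begin{enumerate}[1)]
\item $\widetilde V=V$ on $(-\infty,x_0]$, and $\sup_x\inp x^{\mu_0+j}|\partial^j(\widetilde V-V)|\to0$ for each $j$.
\item $\psi\to0$ in $L^2_{\rm loc}$, and $\tilde\varphi-n_1\varphi-n_2\psi\to0$ in $L^2$.
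\item For each $\delta>0$ there are $e_1,e_2,e_3\in C_c^\infty((-3R,3R))$ such that $e_1-\varphi$, $e_2-\psi$ and $e_3$ tend to $0$ in $L^2$, and $|e_i(x)|\le C_\delta\exp(-|x|^{1/2})$ for $x\le-1$. With $\tilde h=-\partial_x^2+\widetilde V$, and up to errors of norm at most $\delta+o(1)$,
\[
T\tilde he_1=\Lambda\varphi+b\psi,\qquad T\tilde he_2=b\varphi+d\psi,\qquad T\tilde he_3=(x/R-m)e_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf I.} \emph{The well.} Put $k=R^{-\mu_0/2}/\ln R$ and $\Omega=k/R$. Let $R$ run through the values for which $kR=4i_0+2\ell+3$ with $i_0\in\N$. On $L^2(0,\infty)$ consider
\[
h_0=-\partial_x^2+\ell(\ell+1)x^{-2},\qquad h_R=h_0+\Omega^2x^2-k^2 .
\]
Both are essentially self-adjoint on $C_c^\infty((0,\infty))$. The radial oscillator $h_R$ has the simple eigenvalues $4\Omega i$, $i\ge-i_0$. Its real normalized eigenfunctions $\psi_i$ are Laguerre functions, which we extend by zero to $x<0$. With $\alpha=\ell+1/2$ they satisfy $\psi_i\sim A_ix^{\ell+1}$ at $0$, where
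\[
A_i^2=\frac{2\Omega^{\alpha+1}\,\Gamma(i_0+i+\alpha+1)}{(i_0+i)!\,\Gamma(\alpha+1)^2}\asymp\Omega\,(k^2+4\Omega i)^\alpha .
\]
On a bounded interval, the Volterra equation from $0$ gives $|\psi_i|\le C|A_i|$ uniformly for $|\Omega i|\le1$. It also gives $\psi_i/A_i\to x^{\ell+1}$ in $C^1$ for fixed $i$. For $x\ge3R/2$ the potential exceeds $5k^2/4$. So for fixed $i$ the function $\psi_i$ and its derivative are $\vO(R^{-\infty})$ on $[2R,\infty)$, with any polynomial weight.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,x_0]$ and to $0$ on $[2x_0,\infty)$. Put $q=[-\partial_x^2,\chi]\varphi$. If $\varphi=c_0x^{-\ell}$ for $x\ge x_0$, partial integration gives $\inp{x^{\ell+1},q}=-(2\ell+1)c_0\ne0$. Put $\psi=\psi_0$, with the sign that makes $\inp{\psi,q}>0$, and define
\[
T=b/\inp{\psi,q}\asymp|A_0|^{-1}\asymp R^{1/2}k^{-\ell-1}.
\]
By \eqref{eq:ell},
\[
T\asymp R^\ell(\ln R)^{\ell+1},\qquad\Omega T\asymp(\ln R)^\ell\to\infty .
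\]

{\bf II.} \emph{The new zero mode.} Let $y=-(h_R+d/T)^{-1}q$. We claim that
\begin{equation}\label{eq:y}
y-(1-\chi)\varphi+\epsilon^{-1}\psi\to0\quad\text{in }L^2(0,\infty).
\end{equation}
The component of $y$ along $\psi$ is $-b/d=-\epsilon^{-1}$. For small $\gamma>0$, the components with $0<|\Omega i|\le\gamma$ have total squared norm at most
\[
C\sum_{0<|\Omega i|\le\gamma}\frac{\Omega(k^2+\Omega|i|)^\alpha}{(\Omega i)^2}\le C(\Omega T)^{-2}+C\gamma^{\alpha-1}.
\]
Let $F_\gamma(E)=\chi_+(|E|/\gamma)/E$. Since $h_R+d/T\to h_0$ in the strong resolvent sense, $F_\gamma(h_R+d/T)q\to F_\gamma(h_0)q$. Moreover $h_0(1-\chi)\varphi=-q$ and $\ker h_0=\{0\}$, so $-F_\gamma(h_0)q\to(1-\chi)\varphi$ as $\gamma\to0$. As $\alpha>1$, this proves \eqref{eq:y}. By the differential equation, $y\to\varphi$ also in $C^\infty([3x_0,4x_0])$.

For $x\ge3R/2$ the solution $y$ has no zeros, and $S=-y'/y\ge k$. So $y$ is $\vO(R^{-\infty})$ beyond $2R$. In the variable $x/R$ the equation is semiclassical with parameter $1/(kR)$. The Liouville--Green expansion \cite[Chapter 10]{Ol} gives $|S^{(j)}|\le C_jkR^{-j}$ on $[2R,5R]$.

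Let $\chi_1$ be smooth with values in $[0,1]$, equal to $0$ on $(-\infty,3]$ and to $1$ on $[4,\infty)$. Define
\[
w=\varphi+\chi_1(x/x_0)(y-\varphi)\quad\text{for }x\le3R,
\]
and continue $w$ to $x\ge3R$ by
\[
-w'/w=\widetilde S:=S+\chi_1(x/R)(\ell/x-S).
\]
Then $w''=\widetilde Vw$ with a smooth $\widetilde V$, as follows.
\begin{itemize}
\item For $x\le3x_0$ and for $x\ge4R$ we have $\widetilde V=V$.
\item On $[3x_0,4x_0]$ we have $\widetilde V=w''/w\to V$ in $C^\infty$.
\item On $[4x_0,3R]$ we have $\widetilde V-V=\Omega^2x^2-k^2+d/T$.
\item On $[3R,4R]$ we have $\widetilde V=\widetilde S^2-\widetilde S'$.
\end{itemize}
On $[4x_0,4R]$ this gives $\partial^j(\widetilde V-V)=\vO(k^2R^{-j})$. Since $k^2=o(R^{-\mu_0})$, 1) follows. Beyond $3R$ we have $\widetilde S\ge\ell/x$, so the norm of $w$ there is $\vO(R^{-\infty})$. Thus $w-\varphi+\epsilon^{-1}\psi\to0$ in $L^2(\R)$, and 2) holds with $\tilde\varphi=-w/\norm w$.

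{\bf III.} \emph{Quasi-modes.} Let $\chi_R=1-\chi_+(2|x|/3R)$ and $\psi_i^\circ=\chi_R(1-\chi)\psi_i$. For fixed $i$ the function $T\psi_i$ is bounded in $C^1([x_0,4x_0])$. Therefore
\begin{equation}\label{eq:qm}
T\tilde h\psi_i^\circ=(4\Omega Ti+d)\psi_i^\circ-T[-\partial_x^2,\chi]\psi_i+o(1),
\end{equation}
and the commutator term is bounded. For $i=0$ that term, with its sign, converges to a fixed function $\tilde q$, and $\inp{\varphi,\tilde q}=\lim T\inp{q,\psi}=b$.

The kernel of $-\partial_x^2+V$ is $\C\varphi$, so $\tilde q-b\varphi$ lies in the closure of its range. Choose $\zeta\in C_c^\infty(\R)$, independent of $R$, with $\norm{(-\partial_x^2+V)\zeta-\tilde q+b\varphi}\le\epsilon\delta$. Then
\[
e_2=\psi_0^\circ-\zeta/T,\qquad e_1=\chi_Rw+\epsilon^{-1}e_2
\]
have the required properties.

Write $(x/R)\psi=\sum_i\gamma_i\psi_i$ and $m=\gamma_0$. The virial theorem gives $\norm{(x/R)\psi}^2=1/2$. Since $\psi$ is negligible beyond $2R$, we get $1/5\le m\le1$. From $h_R(x\psi)=-2\psi'$ and $\norm{\psi'}\le k$ we get $\sum_ii^2\gamma_i^2\le1/4$. Put
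\[
e_3=\sum_{0<|i|\le1/\delta}\frac{\gamma_i}{4\Omega Ti}\,\psi_i^\circ .
\]
By \eqref{eq:qm} and $\Omega T\to\infty$, this completes the proof of 3).
\end{proof}

\subsection{One transfer}
Let $p=-\i\partial_s$ and fix $\Psi\in L^2(\R^2)$. A \emph{stage} consists of a prepared pair $(V,\varphi)$, a real $I\in C_c^\infty((0,\infty))$, and a function $g(s)$ with $\norm g\le1$ and $\hat g\in C_c^\infty((1/2,1))$. With $H$ given by \eqref{eq:3b}, its \emph{defect} is
\[
\limsup_{t\to\infty}\norm{\e^{-\i tH}\Psi-\varphi\otimes\e^{-\i tp^2}g}.
\]

\begin{lemma}\label{lem:step}
Given a stage, $\epsilon\in(0,1)$ and $N\in\N$, there is a stage $(\widetilde V,\tilde\varphi,\tilde I,\tilde g)$ whose defect exceeds the given one by at most $C\epsilon$, with $C$ absolute. Moreover $\widetilde V=V$ on $(-\infty,N]$, $\norm{1_{\{|x|\le N\}}\tilde\varphi}\le2\epsilon$, and
\[
|\partial^j(\widetilde V-V)|+\frac{|\partial^j(\tilde I-I)|}{\ln^2(2+|x|)}\le\epsilon\inp x^{-\mu_0-j}\quad\text{for }j\le N .
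\]
\end{lemma}

\begin{proof}
Take $\mathsf M$ and $f$ from Lemma \ref{lem:two}, and apply Lemma \ref{lem:well} with $x_0\ge N$. We shall choose $\delta$ small, then a time $t_0$ large, and finally $R$ large. Put
\[
G(\sigma)=m^{-1}\int_0^\sigma f,\qquad\tilde I=I+R^{-1}G(\cdot/T),
\]
and let $\widetilde H$ be the new Hamiltonian. The function $G$ is supported in $(1/2,4)$, and $R^{-1}\asymp T^{-\mu_0}(\ln T)^{1+\mu_0}$. So for large $R$ only the assertion about the defect needs proof. Note that $R\ll T\ll R^2$.

{\bf I.} \emph{An approximate solution.} Let $(c_1,c_2)(\sigma,\xi)$ be the solution in Lemma \ref{lem:two} with $v=2\xi$, and let $c_3=-m^{-1}f(2\xi\sigma)c_2$. For $0\le t\le10T$ put $\Phi(t)=\sum_{i=1}^3e_i\otimes w_i(t)$, where
\[
\hat w_i(t,\xi)=\exp\Big(-\i t\xi^2-\frac\i R\int_0^tG(2\xi t'/T)\,\d t'\Big)c_i(t/T,\xi)\,\hat g(\xi).
\]
Differentiating in $\xi$ gives, for $j\le2$,
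\begin{equation}\label{eq:mom}
\norm{\inp s^j\e^{\i tp^2}w_i(t)}\le\begin{cases}C,&t\le T/4,\\C(T/R)^j,&t\le10T.\end{cases}
\end{equation}

We have $\e^{\i tp^2}\e^{\i\kappa s}\e^{-\i tp^2}=\e^{2\i\kappa tp}\e^{\i\kappa s-\i\kappa^2t}$. Fourier expansion of $G$ and \eqref{eq:mom} therefore give
\[
\norm{(G(s/T)-G(2tp/T))w_i(t)}\le C/R,
\]
and likewise for $G'$. By Taylor's formula on $|x|\le3R$,
\[
R^{-1}G\Big(\frac{s+x}T\Big)\Phi=\Big(R^{-1}G(2tp/T)+\frac x{mRT}f(2tp/T)\Big)\Phi+\vO(R^{-2}+RT^{-2}).
\]
The error is $o(1/T)$, and the first term on the right is cancelled by the phase in $w_i$. Also $(x/R)e_1\to0$ and $(x/R)e_3\to0$. Thus, up to $o(1)$, the vector $T(\widetilde H-I(s+x)-\i\partial_t)\Phi$ is given at momentum $\xi$ by a phase times $\hat g(\xi)$ times
\[
\sum_{i=1}^3c_i\,T\tilde he_i+\frac{f(2\xi\sigma)}m\,c_2\,\frac xR\,e_2-\i(\partial_\sigma c_1)\varphi-\i(\partial_\sigma c_2)\psi .
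\]
By Lemma \ref{lem:well} 3) and the equation for $c$, this has norm at most $C_\epsilon\delta+o(1)$.

{\bf II.} \emph{The old potential.} All velocities $2\xi$ exceed $1$. By non-stationary phase,
\begin{equation}\label{eq:nsp}
\norm{1_{\{s\le t/2\}}w_i(t)}\le Ct^{-2}\norm{\inp s^2\e^{\i tp^2}w_i(t)} .
\end{equation}
For large $t$, if $I(s+x)\ne0$ then $s\le t/2$ or $x\le-t/10$. With \eqref{eq:mom} and the decay of the $e_i$ to the left, we get
\[
\int_{t_0}^{10T}\norm{I(s+x)\Phi(t)}\,\d t\le C_{\epsilon,\delta}(t_0^{-1}+TR^{-2}).
\]
As $R\to\infty$ we have $\norm{\widetilde H-H}\to0$ and $\Phi(t_0)\to\varphi\otimes\e^{-\i t_0p^2}g$. By Duhamel's formula we can thus arrange that $\norm{\e^{-10\i T\widetilde H}\Psi-\Phi(10T)}$ exceeds the old defect by at most $\epsilon$.

{\bf III.} \emph{Later times.} Put $\tilde g=\e^{10\i Tp^2}(n_1w_1+n_2w_2)(10T)$. Then $\norm{\tilde g}\le1$, and its Fourier transform is smooth and supported in $\supp\hat g$. By Lemmas \ref{lem:two} and \ref{lem:well}, $\Phi(10T)$ is within $C\epsilon+o(1)$ of the value at $t=10T$ of $\tilde\varphi\otimes\e^{-\i tp^2}\tilde g$.

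This function solves the Schr\"odinger equation for $\widetilde H-\tilde I(s+x)$ exactly. For $t\ge10T$, if $\tilde I(s+x)\ne0$ then again $s\le t/2$ or $x\le-t/10$. As in \eqref{eq:nsp}, the integral of the error over $[10T,\infty)$ is $\vO(TR^{-2})$, which tends to zero.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:ex}}
Start with a positive normalized $\varphi_0$ having the prescribed tails. Put $V_0=\varphi_0''/\varphi_0$ and $I_0=0$, and take any allowed $g_0$ with $\norm{g_0}=1$. For $\Psi=\varphi_0\otimes g_0$ this stage has defect zero.

Suppose stage $n$, with Hamiltonian $H_n$, has defect less than $1/10$. Choose $t_n\ge n+1$, larger than the previous times, such that
\[
\norm{\e^{-\i t_nH_n}\Psi-\varphi_n\otimes\e^{-\i t_np^2}g_n}<\tfrac1{10},\qquad\norm{1_{\{|x|>\sqrt{t_n}\}}\varphi_n}<\tfrac1{10}.
\]
Apply Lemma \ref{lem:step} with $N\ge t_n$ and $\epsilon=c\,2^{-n}/t_n$, where $c$ is a small absolute constant. Then all defects stay below $1/10$. The potentials converge to functions $V$ and $I$ with the stated bounds. The limiting Hamiltonian satisfies $t_n\norm{H-H_n}\le1/10$, and $\norm{1_{\{|x|\le n\}}\varphi_n}\le2^{-n}/10$. With $\Pi_n=1_{\{n<|x|\le\sqrt{t_n}\}}$ we conclude that
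\begin{equation}\label{eq:esc}
\norm{\Pi_n\e^{-\i t_nH}\Psi}\ge1/2\quad\text{for all }n\ge1 .
\end{equation}

Next we check that the two pair Hamiltonians have only negative eigenvalues. For the one containing $I$ this holds because $I=0$ on a half-line. The operator $-\partial_x^2+V$ has no positive eigenvalue, since $V\to0$ and $V'\in L^1$. Suppose $\phi$ is an eigenfunction with eigenvalue zero. On $(-\infty,\sqrt{t_n}]$ we have $V=V_n$, so $\phi$ is a multiple of $\varphi_n$ there. This gives $\norm{1_{\{|x|\le n\}}\phi}\le2^{-n}\norm\phi$ for all $n$, whence $\phi=0$. All channel eigenfunctions therefore decay exponentially, and the channel wave operators exist by Cook's method, see \cite[Chapter 6]{DG}.

Finally, $\Pi_n\e^{-\i t_nH}\to0$ strongly on the eigenvectors of $H$ and on the range of every $W_\alpha^+$. For eigenvectors, and for channels in which $x$ is bound, this follows from the restriction $|x|>n$. In the other channels $x/t$ has an absolutely continuous limit distribution, and it follows from the restriction $|x|\le\sqrt{t_n}$. By \eqref{eq:esc}, $\Psi$ is not in the closed span of these subspaces. \qed

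\end{document}
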